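\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{question}[theo]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\title[Commensurability classes of right-angled polyhedra]{Right-angled polyhedra form one commensurability class in $\mathbb{H}^8$ and infinitely many in lower dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finite-volume right-angled polyhedra in $\HH^8$: each is tiled by copies of a single polyhedron with $240$ facets. In every dimension from $3$ to $7$, on the other hand, the number of commensurability classes of right-angled polyhedra grows at least exponentially with volume.
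\end{abstract}

\maketitle

\section{Introduction}

The simplest hyperbolic reflection groups are those of right-angled polyhedra, and they underlie many explicit constructions of hyperbolic manifolds; see for instance \cite{ALR,ERT,IMM}. In this paper all polyhedra have finite volume, but they need not be compact. Indeed, a right-angled polyhedron in $\HH^d$ is never compact when $d>4$ \cite{PV}. Potyagailo and Vinberg \cite{PV} described a right-angled polyhedron $P^d\subset\HH^d$ for each $d\le 8$. Dufour \cite{Dufour} showed that there are none for $d>12$, and Kolpakov \cite{Kolpakov} recently showed that there are none for $d>8$.

Doubling along facets turns one right-angled polyhedron into infinitely many, but their reflection groups are all commensurable. Bogachev, Douba and Raimbault \cite{BDR} asked in which dimensions compact Coxeter polyhedra fall into infinitely many commensurability classes, and proved that they do for $d=4,5$, using garlands due to Makarov \cite{Makarov}. Noncompact families appear in \cite{GMZZ}. A positive answer to such a question needs only a construction, whereas a negative answer requires control of all the polyhedra in a given dimension. We consider the right-angled version.

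\begin{question}\label{question}
For which $d$ do the right-angled polyhedra in $\HH^d$ fall into infinitely many commensurability classes?
\end{question}

\noindent Two polyhedra are called \emph{commensurable} if their reflection groups have conjugate subgroups of finite index. We answer Question \ref{question} in every dimension.

\begin{theo}\label{Main}
There are infinitely many commensurability classes of right-angled polyhedra in $\HH^d$ for $2\le d\le 7$, and there is exactly one for $d=8$.
\end{theo}

\noindent The second assertion comes from a complete classification, which is our principal result. No arithmeticity is assumed in it.

\begin{theo}\label{classification}
Every right-angled polyhedron in $\HH^8$ is isometric to a union of tiles of the tessellation of $\HH^8$ by reflected copies of $P^8$. In particular, its reflection group is conjugate to a finite-index subgroup of that of $P^8$, and is arithmetic.
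\end{theo}

A union of several tiles is cut in two by a wall of the tessellation. Thus the right-angled polyhedra in $\HH^8$ are precisely those obtained from copies of $P^8$ by repeatedly gluing two polyhedra along isometric facets. One dimension lower this rigidity is lost.

\begin{theo}\label{quantitative}
Let $3\le d\le 7$. There is $c>1$ such that, for all large $V$, there are at least $c^V$ pairwise incommensurable right-angled polyhedra in $\HH^d$ of volume at most $V$, none of which is quasi-arithmetic.
\end{theo}

The earlier work closest to Theorem \ref{classification} is \cite{Kolpakov}. From it we take the idea of comparing the distances from a base point to the facets, and of exploiting the gain that comes from projecting to a face; a related idea goes back to Nikulin \cite{Nikulin}. Kolpakov applies this to one extremal face, in order to reach a contradiction when $d\geq 9$. We apply it to every $2$-dimensional face in turn, from the farthest to the nearest, and use it to carry an integral structure across the whole polyhedron.

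The polyhedra of Theorem \ref{quantitative} are hybrids in the sense of Gromov and Piatetski-Shapiro \cite{GPS}. Noncompact Coxeter polyhedra were glued in this way by Ruzmanov \cite{Ruzmanov} and Vinberg \cite{Vinberg15}. The point here is that a second right-angled piece $M^d$ is available up to dimension $7$. For even $d$ our two pieces have the same ambient group, so the argument of \cite{BDR} does not separate the commensurability classes. We use horoball packings instead, in the spirit of \cite{GHH}.

We do not settle the question of \cite{BDR} for compact Coxeter polyhedra in $\HH^6$. Nor do we know whether our construction accounts for everything in dimension $7$.

\begin{question}
Is every right-angled polyhedron in $\HH^7$ tiled by copies of $P^7$ and $M^7$?
\end{question}

\subsection*{Structure of the paper} Section \ref{prelim} collects facts on right-angled polyhedra and unimodular lattices. The polyhedra $P^d$ and $M^d$ are described in Section \ref{pieces}. Section \ref{rigidity} contains the rigidity argument. In Section \ref{proofs} we build garlands and prove Theorems \ref{Main}, \ref{classification} and \ref{quantitative}.

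\section{Right-angled polyhedra and lattices}\label{prelim}

\subsection{Definitions}

Let $f_0,\dots,f_d$ be an orthogonal basis of $\RR^{d,1}$ with $\ip{f_0}{f_0}=-1$ and $\ip{f_i}{f_i}=1$ for $i\geq1$. We view $\HH^d$ as a sheet of the hyperboloid $\ip xx=-1$. The \emph{norm} of a vector $v$ is $\ip vv$. If the norm is positive, the \emph{mirror} of $v$ is the hyperplane $v^\perp\cap\HH^d$.

Let $P\subset\HH^d$ be a right-angled polyhedron and $\Gamma_P$ its reflection group. We identify each facet with its outward unit normal, and write $\Delta$ for the set of these vectors. The following facts are standard \cite{Vinberg85,PV}.

\begin{itemize}
\item[(R1)] For distinct $e,e'\in\Delta$, either $\ip e{e'}=0$ or $\ip e{e'}\le-1$.
\item[(R2)] The faces of codimension $j$ meeting $\HH^d$ correspond to the sets $J\subset\Delta$ of $j$ pairwise orthogonal vectors. The facets of the face $J$ correspond to the elements of $\Delta_J=\Delta\cap J^\perp$.
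\item[(R3)] If $\ip e{e'}=-1$, then the null vector $e+e'$ represents an ideal vertex of $P$. The facets through an ideal vertex form $d-1$ such pairs, and vectors from different pairs are orthogonal.
\end{itemize}

The horospherical section at an ideal vertex is therefore a rectangular box. If the null vector $\eta$ represents the vertex, the side lengths of this box on the horosphere $\ip x\eta=-1$ are the numbers $\ell$ given by $e+e'=\ell\eta$.

A \emph{polygon} of $P$ is a $2$-dimensional face $J$, and its \emph{sides} are the elements of $\Delta_J$. By (R2) and (R3), two distinct sides are consecutive exactly when their product is $0$ or $-1$. Their common vertex is finite in the first case and ideal in the second.

For the notion of a quasi-arithmetic lattice we refer to \cite[\S2]{BDR}; arithmetic lattices are quasi-arithmetic. We need only two facts. First, the adjoint trace field of $\Gamma_P$ is generated by the cyclic products $\ip{e_1}{e_2}\ip{e_2}{e_3}\cdots\ip{e_m}{e_1}$ with $e_i\in\Delta$ \cite[Thm.~5]{Vinberg71}. Second, a nonuniform quasi-arithmetic lattice has adjoint trace field $\QQ$, because a compact Galois conjugate of the ambient group cannot contain a nontrivial unipotent element.

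\subsection{Unimodular lattices}

A subgroup of $\RR^{d,1}$ spanned by linearly independent vectors is \emph{unimodular} if their Gram matrix has integer entries and determinant $\pm1$. By a \emph{unimodular lattice} we mean such a subgroup of rank $d+1$. A unimodular lattice containing a vector of norm $1$ is isometric to $\ZZ^{d,1}=\bigoplus_i\ZZ f_i$ \cite[Ch.~V]{Serre}.

\begin{lem}\label{unique}
Let $N\subset\RR^{d,1}$ be a unimodular subgroup of signature $(d-1,1)$, and let $\nu$ be a unit vector orthogonal to $N$. Then $N\oplus\ZZ\nu$ is the only unimodular lattice containing $N$.
\end{lem}

\begin{proof}
Such a lattice $\Lambda$ splits as $N\oplus(\Lambda\cap N^\perp)$, and the second summand is unimodular of rank one.
\end{proof}

\section{The polyhedra $P^d$ and $M^d$}\label{pieces}

\subsection{Description}

The mirrors of the vectors of norm $1$ in $\ZZ^{d,1}$ form a locally finite family, any two members of which are orthogonal or disjoint. They cut $\HH^d$ into congruent chambers, and $P^d$ denotes one of them.

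We recall its properties from \cite{Vinberg67,PV,ERT}. For $2\le d\le 9$, the group of automorphisms of $\ZZ^{d,1}$ preserving $\HH^d$ is the reflection group of a simplex. The chamber $P^d$ is the union of the images of this simplex under the subgroup generated by the simple roots of norm $2$. This subgroup is finite for $d\le8$, and is of affine type $\widetilde E_8$ for $d=9$. For $d=2,\dots,8$, the chamber $P^d$ is a right-angled polyhedron with
\[
3,\ 6,\ 10,\ 16,\ 27,\ 56,\ 240
\]
facets respectively, and the simplex has a single ideal vertex. For $3\le d\le8$ each facet of $P^d$ is congruent to $P^{d-1}$. Comparing consecutive numbers in the list, we see that each facet of $P^d$ then has at least two nonadjacent facets.

Now let $3\le d\le7$, and put
\[
L=\ZZ^{d-1,1}\oplus\ZZ\sqrt2f_d\subset\RR^{d,1}.
\]
Call $v\in L$ \emph{split} if its norm is $1$ or $2$ and divides $\ip vx$ for every $x\in L$.

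\begin{lem}\label{Mexists}
The mirrors of the split vectors of $L$ cut $\HH^d$ into right-angled polyhedra.
\end{lem}

\begin{proof}
The product of two split vectors is divisible by both norms, so distinct mirrors are orthogonal or disjoint. It remains to see that the chambers have finitely many facets and finite volume.

Identify $L$ with the orthogonal complement of $r=f_d-f_{d+1}$ in $\ZZ^{d+1,1}$, by sending $\sqrt2f_d$ to $f_d+f_{d+1}$. Suppose $e\in\ZZ^{d+1,1}$ has norm $1$ and its mirror meets that of $r$. Then $\ip er\in\{0,\pm1\}$. In the first case $e$ is a split vector of $L$. In the second case $2e\mp r$ is a split vector of norm $2$, with the same mirror in $r^\perp$. Conversely, if $v$ is split of norm $2$, then $(v+r)/2$ is a vector of norm $1$ in $\ZZ^{d+1,1}$.

Hence the chambers are hyperplane sections of copies of $P^{d+1}$. As $d+1\le8$, they are polyhedra.
\end{proof}

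Reflections in split vectors preserve $L$, so these chambers are congruent. We denote any one of them by $M^d$.

\subsection{The picture from a cusp}\label{cusp}

Let $\xi=f_0+f_1$, a null vector of both $\ZZ^{d,1}$ and $L$. We use the upper half-space coordinates
\[
h=-1/\ip x\xi,\qquad y_i=h\ip x{f_i}\quad(2\le i\le d),
\]
which put $\xi$ at infinity.

The vectors of norm $1$ in $\ZZ^{d,1}$ orthogonal to $\xi$ are $\pm f_i+m\xi$ with $i\ge2$ and $m\in\ZZ$. Their mirrors are the vertical hyperplanes $y_i\in\ZZ$. For $L$ the vertical mirrors are the same when $i<d$, and the remaining ones are given by $y_d\in\sqrt2\,\ZZ$. In both families every other mirror is a hemisphere of radius $\ip vv^{1/2}/|\ip v\xi|\le1$. The mirror of $f_1$ belongs to both families, and is the unit hemisphere centered at the origin.

Let $T_j$ be the copy of $P^d$ that has $\xi$ as a vertex and lies over $[0,1]^{d-2}\times[j-1,j]$. Let $M$ be the copy of $M^d$ that has $\xi$ as a vertex and lies over $[0,1]^{d-2}\times[-\sqrt2,0]$. Near its top, the mirror of $f_1$ is higher than every other hemisphere, so it carries a facet of $T_1$ and a facet of $M$. Write $H_0$ for the hyperplane $y_d=0$.

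\begin{lem}\label{interface}
The polyhedra $T_1$ and $M$ have the same facet $C$ in $H_0$. At every ideal vertex of $C$, the section of $T_1\cup M$ is similar to a box with sides $1,\dots,1,1+\sqrt2$.
\end{lem}

\begin{proof}
In both families, the mirrors crossing $H_0$ are orthogonal to it, and are those of the vectors of norm $1$ in $\ZZ^{d-1,1}$. This gives the first assertion. The second is clear at $\xi$. Any other ideal vertex of $C$ is the image of $\xi$ under an automorphism of $\ZZ^{d-1,1}$. Extended so as to fix $f_d$, this automorphism preserves both families of mirrors.
\end{proof}

\section{Rigidity in dimension eight}\label{rigidity}

This section is devoted to the following statement.

\begin{prop}\label{integral}
Let $P\subset\HH^d$ be a right-angled polyhedron with $d\ge8$. Then $\Delta$ is contained in a unimodular lattice.
\end{prop}

\subsection{Ordering the polygons}

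Choose a point $o$ in the interior of $P$ such that the \emph{heights} $k(e)=-\ip oe>0$ of the facets $e\in\Delta$ are pairwise distinct. For a polygon $J$, put $\rho(J)=\sum_{e\in J}k(e)^2$. List the polygons so that $\rho$ is nonincreasing.

Proceeding along this list, we will attach to each polygon $J$ a unimodular lattice $\Lambda_J$ in such a way that
\begin{equation}\label{goal}
\begin{gathered}
\Lambda_J\supset J\cup\Delta_J,\quad\text{and}\\
\Lambda_J=\Lambda_{J'}\ \text{ whenever $J$ and $J'$ share an edge.}
\end{gathered}
\end{equation}
Any two $2$-faces of a convex polytope are joined by a chain of $2$-faces in which successive members share an edge. So all the $\Lambda_J$ will be equal, and Proposition \ref{integral} will follow.

For the rest of the section, fix a polygon $J$ and assume that the earlier polygons have been given lattices satisfying \eqref{goal}. Let $z$ be the element of $J$ of least height. Put $k=k(z)$ and $J_0=J\setminus\{z\}$.

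A side $a$ of $J$ is \emph{far} if $k(a)>k$, and \emph{near} otherwise. If $a$ is far, then $J_0\cup\{a\}$ is an earlier polygon, and we write $\Lambda^a$ for its lattice. Note that $\Lambda^a$ contains $J$ and $a$.

A polygon sharing with $J$ the edge $J\cup\{a\}$ is obtained from $J$ by replacing some element with $a$. If it is earlier than $J$, then $a$ is far, and by the inductive hypothesis its lattice is $\Lambda^a$. The inductive step therefore amounts to the next lemma.

\begin{lem}\label{step}
There is a unimodular lattice that contains $J\cup\Delta_J$ and is equal to $\Lambda^a$ for every far side $a$.
\end{lem}

Consider an ideal vertex of the polygon $J$. By (R3), the facets through it are the two sides of $J$ that end there, the elements of $J$, and one partner for each element of $J$. Let $z'$ be the partner of $z$. We represent the vertex by the null vector
\[
\zeta=z+z'\in J^\perp .
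\]
The ideal vertex is \emph{far} if $k(z')>k$, and \emph{near} otherwise. Finite vertices are never called near.

\begin{lem}\label{link}
Let $a$ be a far side, and let $b$ be the other side at one of its endpoints.
\begin{enumerate}
\item If this endpoint is not near, then $b\in\Lambda^a$. If moreover $b$ is far, then $\Lambda^b=\Lambda^a$.
\item If this endpoint is an ideal vertex $\zeta$, then $\zeta\in\Lambda^a$.
\end{enumerate}
\end{lem}

\begin{proof}
If the endpoint is finite, then $b$ is a side of $J_0\cup\{a\}$. When $b$ is far, the polygons $J_0\cup\{a\}$ and $J_0\cup\{b\}$ are earlier than $J$ and share an edge. This proves (1) for finite endpoints.

Suppose the endpoint is ideal. Then $z$ and $z'$ are sides of $J_0\cup\{a\}$, which proves (2). If the endpoint is far, then $J_0\cup\{z'\}$ is an earlier polygon having $a$ and $b$ as sides. It shares an edge with $J_0\cup\{a\}$ and an edge with $J_0\cup\{b\}$, and (1) follows.
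\end{proof}

\subsection{Near elements}

The near sides and the near vertices are the \emph{near elements} of $J$. We regard them as vectors of the $3$-dimensional Lorentzian space $J^\perp$. A side \emph{misses} a vertex if it does not end there.

For a side $a$ and an ideal vertex $\zeta=z+z'$ we have $\ip a\zeta=\ip a{z'}$. For distinct ideal vertices $\zeta_i=z+z_i'$ we have $\ip{\zeta_1}{\zeta_2}=-1+\ip{z_1'}{z_2'}$. So (R1) gives
\begin{equation}\label{products}
\begin{gathered}
\ip a\zeta=0\ \text{ if $a$ ends at $\zeta$},\qquad \ip a\zeta\le-1\ \text{ if $a$ misses $\zeta$},\\
\ip{\zeta_1}{\zeta_2}=-1\quad\text{or}\quad\ip{\zeta_1}{\zeta_2}\le-2 .
\end{gathered}
\end{equation}
In particular, distinct near elements have nonpositive product.

Give near sides the \emph{weight} $1$ and near vertices the weight $2$, and extend the weight linearly to formal combinations. The hypothesis $d\geq 8$ is used only in the following inequality.

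\begin{lem}\label{ineq}
If $x$ is a combination of near elements with positive coefficients and weight $w$, then $-6\ip xx<w^2$.
\end{lem}

\begin{proof}
We may assume that $\ip xx<0$. The projection of $o$ to $J^\perp$ is $o'=o+\sum_{e\in J}k(e)e$. Since $J$ has $d-2\ge6$ elements,
\[
-\ip{o'}{o'}=1+\rho(J)>6k^2 .
\]
By the definition of near elements, $0<-\ip{o'}x=-\ip ox\le wk$. The reverse Cauchy--Schwarz inequality for the timelike vectors $o'$ and $x$ now gives
\[
w^2k^2\ge\ip{o'}{o'}\ip xx>-6k^2\ip xx .\qedhere
\]
\end{proof}

\begin{cor}\label{forbidden}
Let $a\ne b$ be near sides and $\zeta\ne\zeta'$ near vertices. Then:
\begin{enumerate}
\item[(i)] $\ip ab>-4/3$, $\ \ip a\zeta>-5/4$ and $\ip\zeta{\zeta'}=-1$;
\item[(ii)] $a$ and $b$ do not both miss $\zeta$;
\item[(iii)] $a$ does not miss both $\zeta$ and $\zeta'$;
\item[(iv)] there is no third near vertex $\zeta''$;
\item[(v)] if $a$ misses $\zeta$ and $b$ misses $\zeta'$, then $\ip ab=0$.
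\end{enumerate}
Each assertion requires only the existence of the elements that occur in it.
\end{cor}

\begin{proof}
For (i), apply Lemma \ref{ineq} to $a+b$, to $a+\zeta$ and to $\zeta+\zeta'$. The last gives $\ip\zeta{\zeta'}>-4/3$, and we conclude by \eqref{products}. If one of the other assertions failed, then (R1) and \eqref{products} would give the corresponding column below, contradicting Lemma \ref{ineq}.
\[
\begin{array}{c|cccc}
 & \text{(ii)} & \text{(iii)} & \text{(iv)} & \text{(v)}\\ \hline
x & a+b+2\zeta & a+\zeta+\zeta' & \zeta+\zeta'+\zeta'' & a+b+\zeta+\zeta'\\
\ip xx & \le-6 & \le-5 & \le-6 & \le-6\\
w & 6&5&6&6
\end{array}\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{step}}

\emph{Suppose first that every side is near.} Let $m$ be the number of sides. We claim that $m=3$.

If all the vertices are finite, then $m\ge5$. The sum $x$ of the sides has weight $m$, and $\ip xx\le m-m(m-3)$. This contradicts Lemma \ref{ineq}. Suppose instead that two sides $a,b$ meet at an ideal vertex and that $m\ge4$. Let $c\ne a$ be the other neighbor of $b$, and $c'\neq b$ the other neighbor of $a$. Then $c\ne c'$, $\ip ac\le-1$ and $\ip b{c'}\le-1$. So $x=2a+2b+c+c'$ has weight $6$ and $\ip xx\le-6$, which is again a contradiction.

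Thus $J$ is a triangle. It is not an ideal triangle, for then the sum of its sides would have weight $3$ and norm $-3$. Its angles are therefore $\pi/2,0,0$, and the Gram matrix of its sides is
\[
\begin{pmatrix}1&0&-1\\0&1&-1\\-1&-1&1\end{pmatrix},
\]
of determinant $-1$. Hence $J\cup\Delta_J$ spans a unimodular lattice, as required.

\medskip
\emph{From now on, suppose that some side is far.} An \emph{arc} is a maximal sequence of consecutive far sides whose intermediate vertices are not near. By Lemma \ref{link}, all the sides $a$ of an arc have the same lattice $\Lambda^a$, which we call the lattice of the arc.

If there are no near elements, the whole boundary is a single arc and we are done. Otherwise every arc has two \emph{ends}, namely the first near element met on leaving it in either direction. By Lemma \ref{link} again, the lattice of an arc contains its ends, so the product of the ends is an integer.

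Suppose that the two ends of some arc coincide, or are consecutive sides, or are a side and one of its endpoints. Then every side of $J$ belongs to this arc or is one of its ends, and the lattice of the arc has the required properties. We may therefore assume that this never happens.

By Corollary \ref{forbidden}(i), two near sides with integer product are consecutive. The same statement then shows that
\begin{equation}\label{ends}
\begin{gathered}
\text{the ends of every arc are a near vertex $\zeta$}\\
\text{and a near element $u$ with $\ip\zeta u=-1$.}
\end{gathered}
\end{equation}
The Gram matrix of $\zeta,u$ has determinant $-1$. By Lemma \ref{unique}, the lattice of the arc is the only unimodular lattice containing $J$, $\zeta$ and $u$. It is spanned by these vectors and a unit vector $\nu\in J^\perp$ orthogonal to $\zeta$ and $u$.

It now suffices to find one arc whose lattice $\Lambda$ contains every near element. Indeed, by the uniqueness just noted, every arc then has lattice $\Lambda$. So $\Lambda$ contains the far sides as well as the near ones.

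\medskip
\emph{Case 1: some arc $A$ has ends $\zeta$ and $a$, where $a$ is a side.} Let $\Lambda$ be the lattice of $A$. We express the other near elements in the basis $\zeta,a,\nu$ of $J^\perp$.

By Corollary \ref{forbidden}(iv), there is at most one other near vertex $\zeta'$. If it exists, then it is an endpoint of $a$ by (iii), and $\ip{\zeta'}\zeta=-1$ by (i). As $\zeta'$ is null, it follows that $\zeta'=\zeta+a\pm\nu\in\Lambda$.

By (ii), any other near side ends at $\zeta$. One of the two sides at $\zeta$ belongs to $A$, so there is at most one other near side $b$. If it exists, then
\[
b=s\zeta\pm\nu,\qquad s=-\ip ab .
\]
So $b\in\Lambda$ provided that $a$ and $b$ are consecutive. Suppose they are not. Going around the boundary we meet $\zeta$, $A$, $a$, then at least one far side, and finally $b$. Hence there is an arc between $a$ and $b$, whose ends are among $a$, $\zeta'$ and $b$. Since $\zeta'$ is an endpoint of $a$, \eqref{ends} forces these ends to be $\zeta'$ and $b$, with $b$ missing $\zeta'$. But $a$ misses $\zeta$, so (v) gives $\ip ab=0$. Thus $a$ and $b$ are consecutive, a contradiction.

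\medskip
\emph{Case 2: the ends of every arc are vertices.} By (iv), there are exactly two near vertices $\zeta,\zeta'$. They divide the boundary into two parts, one of which is an arc. Let $\Lambda$ be its lattice. If the other part is also an arc, there are no further near elements.

Otherwise the other part consists of near sides, since no arc has a side as an end. By (iii), each of these sides ends at $\zeta$ or at $\zeta'$, so there are at most two. If there is one, it is orthogonal to both $\zeta$ and $\zeta'$, and so equals $\pm\nu\in\Lambda$. If there are two, they have the form
\[
b=s\zeta+\varepsilon\nu,\qquad b'=s'\zeta'+\varepsilon'\nu,\qquad\varepsilon,\varepsilon'\in\{\pm1\},
\]
where $s=-\ip b{\zeta'}\ge1$ and $s'=-\ip{b'}\zeta\ge1$ by \eqref{products}. By (v),
\[
0=\ip b{b'}=\varepsilon\varepsilon'-ss'.
\]
Hence $s=s'=1$ and $b,b'\in\Lambda$. This proves Lemma \ref{step}, and with it Proposition \ref{integral}. \qed

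\begin{remark}
Proposition \ref{integral} fails for $d=7$: the facets of $M$ carried by the mirror of $f_1$ and by $y_7=-\sqrt2$ have product $-\sqrt2$. For $d=9$ the proposition would force $P$ to contain the chamber $P^9$, which has infinite volume. This recovers the dimension bound of \cite{Kolpakov}.
\end{remark}

\section{Garlands and commensurability}\label{proofs}

\subsection{Garlands}

Fix $3\le d\le7$ and keep the notation of Section \ref{cusp}. Suppose two right-angled polyhedra lie on opposite sides of a hyperplane and have the same facet in it. Then their union is a right-angled polyhedron, because the facets adjacent to the common one are orthogonal to it and merge in pairs.

Let $H_1$ and $H_2$ be the hyperplanes $y_d=1$ and $y_d=2$. Start with $S_j=T_j$ for $j=1,2,3$. For $j\ge3$, choose a facet of $S_j$ that is not adjacent to the facet in $H_{j-1}$; for $j=3$ we also require that it not pass through $\xi$. Let $H_j$ be its hyperplane, and let $S_{j+1}$ be the reflection of $S_j$ in $H_j$. There is at least one choice for $H_3$, and there are at least two for each later $H_j$.

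For $n\geq4$, we call
\[
G=M\cup S_1\cup\dots\cup S_n
\]
a \emph{garland} of length $n$. The hyperplanes $H_j$ are pairwise disjoint and nested, so Lemma \ref{interface} and the observation above show that $G$ is a right-angled polyhedron. We obtain at least $2^{n-4}$ garlands of length $n$, distinct as subsets of $\HH^d$. Each has volume $\operatorname{vol}M^d+n\operatorname{vol}P^d$, and its section at $\xi$ is the box
\[
\beta=[0,1]^{d-2}\times[-\sqrt2,3].
\]

\begin{lem}\label{nonqa}
No garland is quasi-arithmetic.
\end{lem}

\begin{proof}
Consider the facets carried by the mirror of $f_1$, by $y_d=3$ and by $y_d=-\sqrt2$. Their pairwise products are $-3$, $-1$ and $-\sqrt2$. So the adjoint trace field of the nonuniform lattice $\Gamma_G$ contains $\sqrt2$.
\end{proof}

\subsection{A distinguished cusp}

Write $t\mapsto\bar t$ for the conjugation of $\QQ(\sqrt2)$. Given a box whose side lengths satisfy $\ell_i^2\in\QQ(\sqrt2)$, put $D=\operatorname{diag}(\ell_i^2)$. Let $\delta$ be the ratio of the largest to the smallest absolute value of an eigenvalue of $\bar D^{-1}D$.

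If the reflection groups of two such boxes are commensurable after a similarity, then $A^{T}D'A=\lambda D$ for some invertible rational matrix $A$ and some scalar $\lambda$. Necessarily $\lambda\in\QQ(\sqrt2)$, and
\[
A^{-1}(\bar D')^{-1}D'A=(\lambda/\bar\lambda)\,\bar D^{-1}D .
\]
So $\delta$ depends only on the parabolic fixed point and on the commensurability class of the lattice.

\begin{lem}\label{marker}
In a garland, no other ideal vertex has the same invariant $\delta$ as $\xi$.
\end{lem}

\begin{proof}
At $\xi$ we have $\delta=\big((3+\sqrt2)/(3-\sqrt2)\big)^2$, which lies between $7$ and $8$.

Any other ideal vertex on $H_0$ belongs only to $M$ and $S_1$, since $H_0$ and $H_1$ have only the point $\xi$ in common at infinity. There $\delta=(1+\sqrt2)^4>33$, by Lemma \ref{interface}.

At an ideal vertex off $H_0$, the normals of the facets are all proportional to split vectors of $L$, or all lie in $\ZZ^{d,1}$. Representing the vertex by a vector of the same lattice, we find that the squares of the side lengths are rational. So $\delta=1$.
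\end{proof}

\subsection{Counting commensurability classes}

\begin{prop}\label{bounded}
There is a constant $K$, depending only on $d$, such that each commensurability class contains at most $K$ garlands.
\end{prop}

\begin{proof}
Let $G$ be a garland, put $\Gamma=\Gamma_G$, and let $B$ be the horoball $h\ge1$. Let $W$ be the set of points at which the Busemann function of $B$ is no larger than that of any $\Gamma$-translate of $B$.

For $\gamma\in\Gamma$, the vector $\gamma\xi-\xi$ is a nonnegative combination of outward normals of $G$. Hence $G\subset W$. It follows that $W=\Gamma_\xi G$, and so
\begin{equation}\label{voronoi}
G=W\cap(\beta\times\RR_{>0}).
\end{equation}
All the hemispheres bounding $G$ have radius at most $1$, so $B\subset W$, and the translates of $B$ have disjoint interiors. One of these hemispheres has radius $1$, so some translate is tangent to $B$.

By Lemma \ref{nonqa} and the criterion of Margulis \cite[Ch.~IX]{Margulis}, the commensurator $\Gamma^+$ of $\Gamma$ is a lattice. Let $G'$ be a garland commensurable with $G$, and define $\Gamma'$ and $W'$ likewise. Choose an isometry $g$ with $g\Gamma'g^{-1}\subset\Gamma^+$.

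By Lemma \ref{marker}, the three orbits $\Gamma\xi$, $\Gamma^+\xi$ and $g\Gamma'\xi$ coincide. Composing $g$ with an element of $\Gamma$, we may assume that $g\xi=\xi$. The stabilizer $\Gamma^+_\xi$ preserves every horoball centered at $\xi$, so
\[
\Gamma^+B=\Gamma B\qquad\text{and}\qquad\Gamma^+gB=g\Gamma'B .
\]
In each of these two families the interiors are disjoint and some two members are tangent. Since $B$ and $gB$ are concentric, this forces $gB=B$. So $g$ is a Euclidean isometry of the coordinates $y_i$, and $gW'=W$. By \eqref{voronoi}, the garland $G'=g^{-1}W\cap(\beta\times\RR_{>0})$ is determined by $g$.

It remains to bound the number of possible $g$. Composing with an element of $\Gamma_\xi$, we may assume that $g\beta$ meets $\beta$. The walls of $g\beta$ are mirrors of the crystallographic group $\Gamma^+_\xi$. The number of directions of such mirrors is bounded in terms of $d$, since the point group is a finite subgroup of $\mathrm{GL}_{d-1}(\ZZ)$.

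A nontrivial translation in $\Gamma^+_\xi$ has length at least $1$, because it sends a horoball of the family that is tangent to $B$, and thus has diameter $1$, to another one. So parallel mirrors are at least $1/2$ apart. The number of possibilities for $g\beta$, and hence for $g$, is therefore bounded in terms of $d$.
\end{proof}

\subsection{Proof of the main results}

Let $P\subset\HH^8$ be a right-angled polyhedron. By Proposition \ref{integral}, its unit normals lie in a unimodular lattice. This lattice contains vectors of norm $1$, so after an isometry we may take it to be $\ZZ^{8,1}$. Every facet of $P$ then lies in a wall of the tessellation by copies of $P^8$. So $P$ is a finite union of tiles, and $\Gamma_P$ has finite index in $\Gamma_{P^8}$. The latter has finite index in the automorphism group of $\ZZ^{8,1}$, and is thus arithmetic. This proves Theorem \ref{classification}.

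Now let $3\le d\le7$. By Proposition \ref{bounded}, the garlands of length $n$ represent at least $2^{n-4}/K$ commensurability classes. Their volume is an affine function of $n$, and none is quasi-arithmetic by Lemma \ref{nonqa}. This proves Theorem \ref{quantitative}.

These two theorems give Theorem \ref{Main} for $3\le d\le8$. For $d=2$, there are uncountably many right-angled pentagons up to isometry, while each commensurability class contains only countably many. \qed

\end{document}
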